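\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[textwidth=16.5cm,textheight=23cm,centering]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{conjecture}{Conjecture}[section]

\newcommand{\ue}{\mathrm{e}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\Eu}{\mathrm{Eu}}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\bq}{\mathbf{q}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

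\title[Euler quotients and Ramanujan's function]{Horizontal equidistribution of Euler quotients and of Ramanujan's function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11K06, 11L07, 11A07, 11F30, 11N37}
\keywords{Euler quotients, Wieferich primes, Ramanujan's function, equidistribution, trilinear sums}

\begin{abstract}
We prove that the residue of the Euler quotient $(2^{\varphi(n)}-1)/n$ modulo $n$, divided by $n$, is equidistributed in $[0,1)$ as $n$ runs over the odd integers. We also prove that $\tau(n)/n$ is equidistributed modulo $1$ along the integers at which Ramanujan's function $\tau$ does not vanish. In both cases the error term saves a power of $\log X$. The main tool is a trilinear estimate for $\ue(xg(n))$, where $g$ is multiplicative with rational values, in which the three variables are very short and the real number $x$ may be arbitrarily large.
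\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background and main results}
For coprime integers $a$ and $n\ge1$, the Euler quotient is the integer
\[
\Eu(a,n)=\frac{a^{\varphi(n)}-1}{n}.
\]
Its class modulo $n$ is recorded by the point $\Eu(a,n)/n$ of $\R/\Z$. For a prime modulus this is the Fermat quotient, and an odd prime $p$ is called a Wieferich prime if $p\mid \Eu(2,p)$. Much is known in the vertical direction, where the base varies. Heath-Brown \cite{HB96} showed that the points $\Eu(a,p)/p$ with $1\le a<p$ become equidistributed as $p\to\infty$. For almost all $p$, Shparlinski \cite{Sh11} obtained the same with only $p^{\varepsilon}$ bases. For a fixed base there is the following conjecture of Katz \cite{Ka15}.

\begin{conjecture}[Equidistribution of Fermat quotients]\label{conj:Katz}
The points $\Eu(2,p)/p$ are equidistributed in $\R/\Z$ as $p$ runs over the odd primes.
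\end{conjecture}

The same behaviour is expected of $\tau(p)/p$, where $\tau$ is Ramanujan's function. This expectation underlies the usual model for the primes dividing $\tau(p)$, see \cite{Go97}. The primes with $p\nmid\tau(p)$ are called ordinary.

Until very recently, neither sequence was known to be non-zero in $\R/\Z$ infinitely often. For Fermat quotients, Silverman \cite{Si88} derived this from the $abc$ conjecture. Bachmann \cite{Ba26} proved it unconditionally by adapting a determinant method of Matsusaka \cite{Ma26}, and Ogarko \cite{Og26} then reached more than one third of the primes. In \cite{Ord26} it is shown that the ordinary primes have positive lower density. These results separate the zero class from the others, and do not locate the points on the circle.

We study the horizontal problem over all moduli. Euler quotients to composite moduli were investigated by Agoh, Dilcher and Skula \cite{ADS97} and by Banks, Luca and Shparlinski \cite{BLS07}, with emphasis on their vanishing. For roots of polynomial congruences, equidistribution over all moduli is a theorem of Hooley \cite{Ho64}, which Kowalski and Soundararajan \cite{KS21} extended to general sets given by the Chinese remainder theorem. Their saving comes from the many points attached to a typical modulus. Here each modulus carries a single point, so all cancellation must take place between different moduli. We know of no earlier equidistribution result for either of the two sequences below.

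\begin{theorem}\label{thm:Euler}
For $X\ge3$ and every interval $I\subseteq[0,1)$, we have
\[
\#\Big\{n\le X:\ 2\nmid n,\ \Big\{\frac{\Eu(2,n)}{n}\Big\}\in I\Big\}
=|I|\,\frac X2+O\big(X(\log X)^{-10^{-5}}\big),
\]
with an absolute implied constant.
\end{theorem}

\begin{theorem}\label{thm:tau}
For $X\ge3$ and every interval $I\subseteq[0,1)$, we have
\[
\#\Big\{n\le X:\ \tau(n)\ne0,\ \Big\{\frac{\tau(n)}{n}\Big\}\in I\Big\}
=|I|\cdot\#\{n\le X:\tau(n)\ne0\}+O\big(X(\log X)^{-10^{-5}}\big),
\]
with an absolute implied constant.
\end{theorem}

The integers with $\tau(n)\ne0$ have positive density, by Serre \cite{Se81}. Conversely, a single zero of $\tau$ would produce a set of zeros of positive density. Hence the full sequence $\tau(n)/n$ is equidistributed modulo $1$ if and only if Lehmer's conjecture holds. Theorem \ref{thm:tau} also shows that the integers with $n\mid\tau(n)$ and $\tau(n)\neq0$ have density zero.

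Some information on primes is indispensable. If the reciprocals of the non-Wieferich primes had a finite sum, a positive proportion of integers would be products of distinct Wieferich primes. All such $n$ divide $\Eu(2,n)$, by Lemma \ref{lm:log} below. What we show is that non-vanishing at a positive proportion of primes, however small, already forces exact equidistribution over the integers.

Both theorems follow from a bound for Weyl sums which admits an arbitrary multiplicative twist. We write $\ue(t)=\exp(2\pi it)$.

\begin{theorem}\label{thm:Weyl}
Let $f$ be multiplicative with $|f|\le1$, let $X\ge3$, and let $h$ be an integer with $1\le|h|\le X$. Then each of the sums
\[
\sum_{\substack{n\le X\\ 2\nmid n}}f(n)\,\ue\Big(\frac{h\,\Eu(2,n)}{n}\Big),
\qquad
\sum_{\substack{n\le X\\ \tau(n)\ne0}}f(n)\,\ue\Big(\frac{h\tau(n)}{n}\Big)
\]
is $O\big(X(\log X)^{-10^{-4}}\big)$, with an absolute implied constant.
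\end{theorem}

\subsection{Sketch of the proof}
Both phases have the shape $\ue(xg(n))$ with $g$ multiplicative. For Euler quotients $g(n)=\varphi(n)/n^2$, and $x$ is a huge integer made from the $p$-adic logarithms of $2$. For Ramanujan's function $g(n)=\tau(n)/n$ and $x=h$.

We write almost every modulus as $n=mpqr$, where $p<q<r$ are non-Wieferich (respectively ordinary) primes of size $X^{o(1)}$. This is done with Ramar\'e's identity, as in \cite{MR16}. The long variable $m$ is then frozen, and the phase becomes $\ue(\xi_rg(p)g(q))$ with $\xi_r=xg(m)g(r)$.

Next we restrict $q$ to a small random sample, so that the numbers $g(q)$ have a common denominator $V=X^{o(1)}$. The sum over $q$ now depends on $r$ through two data: the fractional part of $\xi_r/V$, and the integer part modulo the denominator of $g(p)$. A high moment shows that few residues of the integer part make this sum large. The count is of the type introduced by Karatsuba for short Kloosterman sums, see \cite{BG14}. A divisor argument, as in Gallagher's larger sieve \cite{Ga71}, shows that the integer parts cannot gather in few residues. We have no control over the fractional part. It is, however, the same for every $p$, so its cost becomes negligible when many primes $p$ are treated at once.

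The principle that non-concentration and an average over multipliers together yield equidistribution is familiar from the work of Host \cite{Hos95} and of Bourgain, Lindenstrauss, Michel and Venkatesh \cite{BLMV09}.

\section{A trilinear estimate with short variables}\label{sec:trilinear}

From now on $X$ is sufficiently large and $\cL=\log X$. All implied constants are absolute, and $\E$ denotes the average over a finite set.

Let $\cP\subseteq(P,2P]$ and $\cQ\subseteq(Q,2Q]$ be sets of primes, and let $\cR$ be a finite set. We assume that
\begin{equation}\label{eq:ranges}
\cL^{1/20}\le\log P\le \cL^{1/10},\qquad \cL^{3/20}\le\log Q\le\cL^{1/5},
\end{equation}
\begin{equation}\label{eq:sizes}
|\cP|\ge P\cL^{-3},\qquad |\cQ|\ge Q\cL^{-3},\qquad |\cR|\ge\exp(\cL^{5/6}).
\end{equation}
In particular $Q>4P^2$. Fix $\nu\in\{1,2\}$. For every $\ell\in\cP\cup\cQ$, let $g(\ell)$ be a rational number with reduced denominator $\ell^\nu$ and with $|g(\ell)|\le\ell^6$. Let $(\xi_r)_{r\in\cR}$ be real numbers.

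Call an integer $V$ \emph{admissible} if $1\le V\le X^{1/2}$ and all its prime factors lie in $\cQ$. We impose two non-concentration conditions.
\begin{itemize}
\item[(A)] For every admissible $V$ and every integer $a$ with $|a|\le X$, at most $\cL^2P^{1-\nu}Q$ pairs $(p,q)\in\cP\times\cQ$ satisfy $g(q)\equiv a/V\pmod{p^\nu}$.
\item[(B)] For every admissible $V$ and all distinct $r,r'\in\cR$, there are at most $\cL^2$ primes $p\in\cP$ for which $(\xi_r-\xi_{r'})/V$ is at distance less than $1$ from $p^\nu\Z$.
\end{itemize}

\begin{theorem}\label{thm:trilinear}
Assume {\rm(A)} and {\rm(B)}. For all complex coefficients with $|\gamma_q|\le1$, we have
\begin{equation}\label{eq:Sigma}
\Sigma:=\E_{r\in\cR}\,\E_{p\in\cP}\big|\E_{q\in\cQ}\,\gamma_q\,\ue(\xi_rg(p)g(q))\big|\ll\cL^{-1/33}.
\end{equation}
\end{theorem}

\begin{proof}
Put
\[
K=\lceil\cL^{2/5}\rceil,\qquad N=\lceil\exp(\cL^{2/3})\rceil,\qquad s=\lceil\cL^{7/10}\rceil,\qquad
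k=\Big\lceil\frac{10\log P}{\log\cL}\Big\rceil .
\]
Then $k\le 11\log P/\log\cL\le\cL^{1/10}$. From \eqref{eq:ranges} and \eqref{eq:sizes} we get
\begin{equation}\label{eq:parameters}
(k^2/K)^k\le\cL^{-k/5}\le P^{-2},\qquad |\cP|^s\le|\cR|,\qquad (2N)^{1/s}\le2 .
\end{equation}

\emph{Step 1: sampling.} By the triangle inequality $\Sigma\le\E_{\bq}\Sigma(\bq)$, where $\bq=(q_1,\dots,q_K)$ runs over $\cQ^K$ and
\[
\Sigma(\bq)=\E_r\,\E_p\Big|\frac1K\sum_{i\le K}\gamma_{q_i}\,\ue(\xi_rg(p)g(q_i))\Big| .
\]
Fix $\bq$. The integer $V=(q_1\cdots q_K)^\nu$ is at most $\exp(3\cL^{3/5})$, so it is admissible. The numbers $a_i=Vg(q_i)$ are integers, and $|a_ig(p)|\le\exp(4\cL^{3/5})$. Write
\[
\frac{\xi_r}{V}=u_r+\frac{j_r}{N}+\theta_r,\qquad u_r,j_r\in\Z,\quad 0\le j_r<N,\quad 0\le\theta_r<\frac1N,
\]
and define
\[
T_p(u,j)=\frac1K\sum_{i\le K}\gamma_{q_i}\,\ue\big((u+j/N)a_ig(p)\big).
\]
This is bounded by $1$ and has period $p^\nu$ in $u$. Dropping $\theta_r$ changes each phase by $O(\cL^{-1})$, and so
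\begin{equation}\label{eq:rounding}
\Sigma(\bq)=\Sigma'(\bq)+O(\cL^{-1}),\qquad \Sigma'(\bq):=\E_r\,\E_p|T_p(u_r,j_r)| .
\end{equation}

Let $\kappa_p(\bq)$ be the proportion of tuples $(i_1,\dots,i_{2k})\in\{1,\dots,K\}^{2k}$ for which
\begin{equation}\label{eq:congruence}
g(q_{i_1})+\dots+g(q_{i_k})\equiv g(q_{i_{k+1}})+\dots+g(q_{i_{2k}})\pmod{p^\nu}.
\end{equation}
The reduced denominator of $g(p)$ is $p^\nu$, and $p\nmid V$. Orthogonality therefore gives, for every $j$,
\begin{equation}\label{eq:moment}
\sum_{u\bmod p^\nu}|T_p(u,j)|^{2k}\le p^\nu\kappa_p(\bq).
\end{equation}
We set $H(\bq)=\E_p\,p^\nu\kappa_p(\bq)$.

\emph{Step 2: many primes at once.} Let $\sum^*$ denote a sum over ordered tuples of distinct primes $p_1,\dots,p_s\in\cP$, and let $t_+=\max(t,0)$. For numbers $y_p\in[0,1]$, summing over $p_s,\dots,p_1$ in turn gives
\[
\Big(\sum_py_p-s\Big)_+^s\le\sideset{}{^*}\sum y_{p_1}\cdots y_{p_s}.
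\]
We apply this with $y_p=|T_p(u_r,j_r)|^k$, average over $r$, and use Jensen's inequality. By positivity, $j_r$ may then be replaced with a sum over all its possible values. Thus
\begin{equation}\label{eq:amplified}
\Big(\Sigma'(\bq)^k-\frac{s}{|\cP|}\Big)_+^s
\le\sum_{0\le j<N}\frac1{|\cP|^s}\sideset{}{^*}\sum\ \E_r\prod_{i\le s}|T_{p_i}(u_r,j)|^k .
\end{equation}

Given $p_1,\dots,p_s$, put $W=(p_1\cdots p_s)^\nu$, and let $\mu_W(u)$ be the proportion of $r\in\cR$ with $u_r\equiv u\pmod W$. Cauchy's inequality, the Chinese remainder theorem and \eqref{eq:moment} yield
\begin{equation}\label{eq:Cauchy}
\E_r\prod_{i\le s}|T_{p_i}(u_r,j)|^k
\le\Big(\sum_{u\bmod W}\mu_W(u)^2\Big)^{1/2}\prod_{i\le s}\big(p_i^\nu\kappa_{p_i}(\bq)\big)^{1/2}.
\end{equation}
The sum over $u$ is the proportion of pairs $(r,r')$ with $W\mid u_r-u_{r'}$. Now $u_r-u_{r'}$ differs from $(\xi_r-\xi_{r'})/V$ by less than $1$. So for $r\ne r'$, condition (B) leaves at most $\cL^2$ choices for each $p_i$. By \eqref{eq:parameters},
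\[
\frac1{|\cP|^s}\sideset{}{^*}\sum\ \sum_{u\bmod W}\mu_W(u)^2\le\frac1{|\cR|}+\Big(\frac{\cL^2}{|\cP|}\Big)^s\le2\Big(\frac{\cL^2}{|\cP|}\Big)^s .
\]
We insert \eqref{eq:Cauchy} into \eqref{eq:amplified} and apply Cauchy's inequality to $\sum^*$. The right side of \eqref{eq:amplified} is then at most $2N(\cL^2H(\bq)/|\cP|)^{s/2}$. Taking $s$-th roots, we find
\begin{equation}\label{eq:fixedsample}
\Sigma'(\bq)^k\le\frac{s}{|\cP|}+2\cL\Big(\frac{H(\bq)}{|\cP|}\Big)^{1/2}.
\end{equation}

\emph{Step 3: averaging over the sample.} If no index occurs exactly once in $(i_1,\dots,i_{2k})$, the tuple takes at most $k$ values. The proportion of such tuples is at most $(k^2/K)^k\le P^{-2}$.

Suppose instead that the index $i$ occurs exactly once, and fix all coordinates of $\bq$ other than $q_i$. Then \eqref{eq:congruence} reads $g(q_i)\equiv a/V'\pmod{p^\nu}$. Here $V'=\prod_{i'\ne i}q_{i'}^\nu$ is admissible, $|a|\le2k(2Q)^6V'\le X$, and neither depends on $p$ or $q_i$. By (A) and \eqref{eq:sizes}, this holds for a proportion at most $\cL^8P^{-\nu}$ of the pairs $(p,q_i)$. Hence
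\[
\E_\bq H(\bq)\le(2P)^\nu(P^{-2}+\cL^8P^{-\nu})\ll\cL^8 .
\]
By \eqref{eq:fixedsample} we obtain $\E_\bq\Sigma'(\bq)^k\ll\cL^7P^{-1/2}$, which is at most $P^{-1/3}$ for large $X$. It follows that
\[
\E_\bq\Sigma'(\bq)\le P^{-1/(3k)}\le\cL^{-1/33}.
\]
Together with \eqref{eq:rounding}, this proves the theorem.
\end{proof}

\section{Basics on Euler quotients and Ramanujan's function}

The first lemma expresses the classical fact that the Euler quotient is a truncated $p$-adic logarithm.

\begin{lemma}\label{lm:log}
There is an integer $\lambda=\lambda(X)$ such that, for all odd $n\le X$,
\[
\frac{\Eu(2,n)}{n}\equiv\lambda\,\frac{\varphi(n)}{n^2}\pmod 1 .
\]
Every odd prime $p\le X$ divides $\lambda$, and $p^2\mid\lambda$ if and only if $p$ is a Wieferich prime.
\end{lemma}

\begin{proof}
For an odd prime $p$, put $\lambda_p=(p-1)^{-1}\log(2^{p-1})\in p\Z_p$. It has the same valuation as $2^{p-1}-1$. Choose $\lambda$ with $\lambda\equiv\lambda_p\pmod{p^{2e}}$ for all odd prime powers $p^e\le X$. If $p^e\parallel n$, then $y=\varphi(n)\lambda_p$ lies in $p^e\Z_p$, and so
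\[
2^{\varphi(n)}=\exp y\equiv1+y\pmod{p^{2e}}.
\]
Hence $2^{\varphi(n)}-1\equiv\lambda\varphi(n)\pmod{n^2}$.
\end{proof}

We shall work with sets $\sG$ of primes such that
\begin{equation}\label{eq:density}
\#\{p\le y:p\in\sG\}\ge\frac{y}{500\log y}\qquad\text{for all large }y .
\end{equation}

\begin{lemma}\label{lm:Wieferich}
The set of odd non-Wieferich primes satisfies \eqref{eq:density}.
\end{lemma}

Ogarko \cite{Og26} obtains a far larger proportion, and we claim no novelty for the statement. Appendix \ref{app} contains a short proof of the form needed here.

\begin{lemma}[{\cite[Theorem 1.1]{Ord26}}]\label{lm:ordinary}
The primes $p$ with $p\nmid\tau(p)$ have lower natural density greater than $1/500$ among all primes. In particular they satisfy \eqref{eq:density}.
\end{lemma}

Deligne's bound allows us to write $\tau(p)=2p^{11/2}\cos\theta_p$ with $\theta_p\in[0,\pi]$. Thorner's effective Sato--Tate theorem \cite[Theorem 1.1]{Th21} states that, uniformly in intervals $J\subseteq[0,\pi]$ and for large $y$,
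\begin{equation}\label{eq:ST}
\frac{\#\{p\le y:\theta_p\in J\}}{\pi(y)}=\frac2\pi\int_J\sin^2\theta\,\ud\theta+O\Big(\frac{\log\log y}{\sqrt{\log y}}\Big).
\end{equation}
We use it only to see that non-zero values of $\tau$ are seldom small.

\begin{lemma}\label{lm:size}
For $M\ge3$, the number of $m\le M$ with $0<|\tau(m)|<M^3$ is $O(M(\log M)^{-2/5})$.
\end{lemma}

\begin{proof}
Call $p$ deficient if $|\tau(p)|<p^5$. A deficient prime in $(\sqrt y,y]$ has $|\cos\theta_p|<y^{-1/4}$. By \eqref{eq:ST} there are $O(y(\log y)^{-7/5})$ deficient primes up to $y$. Write $m=m_1m_2$, where $m_1$ is the product of the non-deficient primes that divide $m$ exactly once. Then
\[
\sum_{m\le M}\log m_2\le M\sum_{\substack{p\le M\\ p\text{ deficient}}}\frac{\log p}{p}+O(M)\ll M(\log M)^{3/5}.
\]
Apart from $O(M(\log M)^{-2/5})$ exceptions we therefore have $m_2\le M^{1/5}$ and $m>M^{4/5}$. For such $m$, either $\tau(m)=0$ or $|\tau(m)|\ge m_1^5>M^3$.
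\end{proof}

\section{Factorization of the modulus}

Let $\sG$ be the set in Lemma \ref{lm:Wieferich} or the set in Lemma \ref{lm:ordinary}. By a \emph{box} we mean a triple of subsets
\[
\cP\subseteq(P,2P],\qquad \cQ\subseteq(Q,2Q],\qquad \cR\subseteq(R,2R]
\]
of $\sG$ which satisfies \eqref{eq:ranges}, \eqref{eq:sizes} and $\log R\le\cL^{19/20}$. To a box we attach $M=X/(PQR)$. Note that $X^{9/10}\le M\le X$ and $2R\le X^{1/10}$.

\begin{proposition}\label{prop:factorization}
Let $f$ and $g$ be multiplicative, with $|f|\le1$ and $g$ real-valued, and let $x\in\R$. For a box and an integer $m$, let $\Sigma_m$ be the average in \eqref{eq:Sigma} with
\[
\gamma_q=f(q),\qquad \xi_r=xg(m)g(r).
\]
Then
\[
\sum_{n\le X}f(n)\ue(xg(n))\ll X\cL^{-10^{-4}}+X(\log\cL)^3\sup_{\mathrm{boxes}}\frac1M\sum_{m\le M}|f(m)|\,\Sigma_m .
\]
\end{proposition}

\begin{proof}
Consider the three ranges
\[
\big(\ue^{\cL^{1/20}},\ue^{\cL^{1/10}}\big],\qquad
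\big(\ue^{\cL^{3/20}},\ue^{\cL^{1/5}}\big],\qquad
\big(\ue^{\cL^{9/10}},\ue^{\cL^{19/20}}\big].
\]
Cover each of them, starting from its left endpoint, by consecutive intervals $(Y,(1+\cL^{-1})Y]$. This cuts the primes of $\sG$ in these ranges into $O(\cL^2)$ blocks. Discard every block with fewer than $Y\cL^{-3}$ elements. The reciprocals of the discarded primes sum to $O(\cL^{-1})$.

Let $\sG_1,\sG_2,\sG_3$ be the sets of primes that remain in the three ranges. A choice of one remaining block from each range is a box, with $P,Q,R$ the corresponding values of $Y$. By \eqref{eq:density} and partial summation,
\[
10^{-4}\log\cL-O(1)\le\sum_{p\in\sG_i}\frac1p\le\log\cL\qquad(i=1,2,3).
\]
By the upper bound sieve, only $O(X\cL^{-10^{-4}})$ integers $n\le X$ lack a prime factor in one of the sets $\sG_i$.

Let $\omega_i(m)$ count the prime divisors of $m$ in $\sG_i$, and put $w(m)=\prod_{i\le3}(1+\omega_i(m))^{-1}$. Suppose that $n$ is not divisible by the square of a prime in $\sG_1\cup\sG_2\cup\sG_3$. Then
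\[
\sum_{\substack{n=mpqr\\ p\in\sG_1,\ q\in\sG_2,\ r\in\sG_3}}w(m)=
\begin{cases}1&\text{if }\omega_1(n)\omega_2(n)\omega_3(n)\ne0,\\0&\text{otherwise,}\end{cases}
\]
and $m,p,q,r$ are pairwise coprime in every term. The integers $n\le2X$ which are divisible by such a square number $O(X\exp(-\cL^{1/20}))$. Each has $O(\cL^3)$ representations as $mpqr$, so they are negligible.

Finally we relax the condition $mpqr\le X$ to $mPQR\le X$. The new terms have $X<n\le(1+\cL^{-1})^3X$, and they contribute $O(X/\cL)$. Up to an error $O(X\cL^{-10^{-4}})$, our sum is therefore
\[
\sum_{\cP,\cQ,\cR}\ \sum_{m\le M}w(m)f(m)\sum_{p\in\cP}\sum_{r\in\cR}f(p)f(r)\sum_{q\in\cQ}f(q)\,\ue\big(xg(m)g(r)g(p)g(q)\big),
\]
where $\cP,\cQ,\cR$ run over the remaining blocks. In absolute value this is at most
\[
X\sum_{\cP,\cQ,\cR}\frac{|\cP||\cQ||\cR|}{PQR}\cdot\frac1M\sum_{m\le M}|f(m)|\,\Sigma_m .
\]
Since $\sum_\cP|\cP|/P\ll\log\cL$, and likewise for $\cQ$ and $\cR$, the proposition follows.
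\end{proof}

\section{Weyl sums and equidistribution}

It remains to verify (A) and (B) in the two cases. We repeatedly use that a non-zero integer of size $X^{O(1)}$ has $O(\cL)$ prime factors.

\subsection{Euler quotients}\label{sec:Euler}
Let $\sG$ be the set of odd non-Wieferich primes, and take
\[
g(n)=\frac{\varphi(n)}{n^2},\qquad \nu=2,\qquad x=h\lambda,
\]
with $\lambda$ as in Lemma \ref{lm:log}. For a prime $\ell$, the number $g(\ell)=(\ell-1)/\ell^2$ has reduced denominator $\ell^2$ and lies in $(0,1)$.

\begin{lemma}\label{lm:AB-Euler}
Conditions {\rm(A)} and {\rm(B)} hold for every box and every $m\le M$.
\end{lemma}

\begin{proof}
Let $\overline q$ be the inverse of $q$ modulo $p^2$. The congruence in (A) is equivalent to
\[
(2\overline q-1)^2\equiv\frac{V-4a}{V}\pmod{p^2}.
\]
If $p\nmid V-4a$, it confines $q$ to at most two classes modulo $p^2$. As $Q>4P^2$, these primes $p$ contribute $O(Q/P)$ pairs in all. The integer $V-4a$ is odd, hence non-zero, so it has $O(\cL)$ prime factors. For each such $p$ the congruence forces $q\equiv2\pmod p$. The total is $O(\cL Q/P)$, which gives (A).

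For (B), we have
\[
t:=\frac{\xi_r-\xi_{r'}}{V}=\frac{\lambda C}{D},\qquad
C=h\varphi(m)\big((r-1)r'^2-(r'-1)r^2\big),\quad D=(mrr')^2V .
\]
Here $|C|,D\le X^3$, and $C\ne0$ because $g(r)$ and $g(r')$ have different denominators. At most two integers $b$ satisfy $|t-b|<1$. Fix one of them, and put $\rho=\lambda C-bD$, so that $|\rho|<D$.

Let $p\in\cP$ satisfy $p^2\mid b$. Since $p\mid\lambda$, we have $p\mid\rho$. If $\rho\ne0$, this leaves $O(\cL)$ primes. If $\rho=0$, then $p^2\mid\lambda C$. But $p$ is not a Wieferich prime, so $p^2\nmid\lambda$ and $p\mid C$. Again only $O(\cL)$ primes are possible.
\end{proof}

We may assume that $f$ vanishes on the even integers. By Lemma \ref{lm:log}, the first sum in Theorem \ref{thm:Weyl} is then $\sum_{n\le X}f(n)\ue(xg(n))$. Theorem \ref{thm:trilinear} and Lemma \ref{lm:AB-Euler} give $\Sigma_m\ll\cL^{-1/33}$ for all $m\le M$. The required bound now follows from Proposition \ref{prop:factorization}.

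\subsection{Ramanujan's function}
Let $\sG$ be the set of ordinary primes, and take
\[
g(n)=\frac{\tau(n)}{n},\qquad \nu=1,\qquad x=h .
\]
Deligne's bound gives $|g(n)|\le n^6$ for all $n$. For $\ell\in\sG$ the reduced denominator of $g(\ell)$ is $\ell$. In particular $g$ is injective on $\sG$.

\begin{lemma}\label{lm:AB-tau}
Conditions {\rm(A)} and {\rm(B)} hold for every box and every $m\le M$ with $|\tau(m)|\ge M^3$.
\end{lemma}

\begin{proof}
The congruence in (A) says that $p\mid V\tau(q)-aq$. This integer vanishes for at most one $q\in\cQ$, and otherwise it has $O(\cL)$ prime factors. The number of pairs is thus $O(P+\cL Q)$, which gives (A).

For (B), note that $|g(m)|\ge M^2\ge X$ and $|g(r)-g(r')|\ge1/(rr')\ge X^{-1/5}$. Hence $t=(\xi_r-\xi_{r'})/V$ satisfies $2\le|t|\le X^8$. If $t$ is at distance less than $1$ from $p\Z$, then $p$ divides the non-zero integer $\lfloor t\rfloor\lceil t\rceil$. This leaves $O(\cL)$ primes.
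\end{proof}

The indicator function of $\tau(n)\ne0$ is multiplicative, so we may assume that $f(n)=0$ whenever $\tau(n)=0$. We apply Theorem \ref{thm:trilinear} when $|\tau(m)|\ge M^3$. For the other $m$ we use $\Sigma_m\le1$ and Lemma \ref{lm:size}. This gives
\[
\frac1M\sum_{m\le M}|f(m)|\,\Sigma_m\ll\cL^{-1/33}+\cL^{-2/5},
\]
and Proposition \ref{prop:factorization} completes the proof of Theorem \ref{thm:Weyl}.

\subsection{Equidistribution}
Apply the Erd\H os--Tur\'an inequality with the frequencies $1\le h\le\cL$, and Theorem \ref{thm:Weyl} with $f=1$. In each of Theorems \ref{thm:Euler} and \ref{thm:tau}, the difference between the count and the main term is
\[
\ll\frac X\cL+\sum_{h\le\cL}\frac{X\cL^{-10^{-4}}}{h}\ll X\cL^{-10^{-5}}.
\]
Both theorems are proved.

\section{Comments and questions}

\subsection{Other bases}
Lemma \ref{lm:log} and Section \ref{sec:Euler} apply to any fixed base $a\ge2$ once $n$ is restricted to integers coprime to $2a$. The constant $1/500$ in \eqref{eq:density} affects only the final exponent. Thus $\Eu(a,n)/n$ is equidistributed over such $n$ whenever the primes with $p\nmid\Eu(a,p)$ have positive lower density.

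\subsection{Limits of the method}
We have made no attempt to optimize the exponents. An error term $o(X/\log X)$ in Theorem \ref{thm:Euler} would imply that the Wieferich primes have density zero among the primes. In Theorem \ref{thm:tau} it would imply the same for the non-ordinary primes. Neither statement is known to us.

Theorem \ref{thm:trilinear} uses three prime factors of the modulus, each in a different role. It says nothing about prime moduli, and Conjecture \ref{conj:Katz} remains open. Products of two primes would be a natural next case.

\appendix

\section{A modular proof of Lemma \ref{lm:Wieferich}}\label{app}

In this appendix $q=\ue(z)$. We use the standard notation $E_k,\Delta,j$ in level one, and $\ct$ denotes the constant term of a $q$-expansion.

Atkin's polynomial $A_n$ is the monic polynomial of degree $n$ such that
\begin{equation}\label{eq:orthogonality}
\ct\big(A_n(j)u(j)E_2\big)=0\qquad\text{whenever }\deg u<n .
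\end{equation}
We need two formulas of Kaneko and Zagier \cite[Theorem 4]{KZ98}, see also \cite[Section 2]{Na23}. For $n\ge2$,
\begin{equation}\label{eq:recurrence}
\begin{split}
A_{n+1}={}&\Big(j-\frac{24(144n^2-29)}{4n^2-1}\Big)A_n\\
&-\frac{36(12n-13)(12n-7)(12n-5)(12n+1)}{n(n-1)(2n-1)^2}A_{n-1},
\end{split}
\end{equation}
and
\begin{equation}\label{eq:closed}
A_n(j)=\sum_{k=0}^n(-1728)^k\binom{n+\frac1{12}}{k}\binom{n-\frac7{12}}{k}\binom{2n-1}{k}^{-1}\alpha_{n-k}(j),
\end{equation}
where $\alpha_m(j)=\sum_{i=0}^m1728^i\binom{-1/12}{i}\binom{-5/12}{i}j^{m-i}$. For integers $a,b$ the number $1728^k\binom{a/12}{k}\binom{b/12}{k}$ is an integer. This is clear away from $2$ and $3$, and at these primes it follows from $v_2(k!)\le k$ and $v_3(k!)\le k/2$.

Let $U$ be the operator $\sum c_mq^m\mapsto\sum c_{2m}q^m$, and put
\[
F=2E_2(2z)-E_2(z)=1+24\sum_{m\ge1}\Big(\sum_{d\mid m,\ 2\nmid d}d\Big)q^m,\qquad S=\sum_{m\ge1}\sigma_{-1}(m)q^m,
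\]
\[
L=(FS)|U-F(z)S(2z)=\sum_{m\ge1}L_mq^m,\qquad \beta_n=\ct\big(A_n(j)L\big).
\]
The denominator of $L_m$ divides $\lcm(1,\dots,2m)$. From here on $n=2^t$ is large. We show that $\beta_n$ is a non-zero rational number whose numerator is small and is divisible by all Wieferich primes in a long range.

\emph{Non-vanishing.} All the numbers $\binom{2n-1}{k}$ are odd, so $A_n$ is $2$-integral by \eqref{eq:closed}. We have $v_2(L_m)\ge-t$ for $m<n$, while the term $\sigma_{-1}(2n)$ gives $v_2(L_n)=-t-1$. As $A_n$ is monic, $v_2(\beta_n)=-t-1$ and $\beta_n\ne0$.

\emph{Size.} The coefficients in \eqref{eq:recurrence} tend to $j-864$ and $432^2$. For $j\in[0,1728]$, both eigenvalues of the limiting transfer matrix have modulus $432$. Its $b$-th power therefore has norm $O(b\,432^b)$, uniformly in $j$. Grouping the transfer matrices in blocks of a large fixed length, we get $A_n(j)\ll433^n$ on $[0,1728]$. Now $\beta_n$ is the integral of $A_n(j(z))L(z)$ along the unit circle from $\ue(1/3)$ to $\ue(1/6)$, where $j(z)\in[0,1728]$. Hence $\beta_n\ll433^n$.

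\emph{Denominator.} The contribution of the $k$-th term of \eqref{eq:closed} to $\beta_n$ has denominator dividing
\[
\binom{2n-1}{k}\cdot\lcm(1,\dots,2n-2k).
\]
Both factors divide $\lcm(1,\dots,2n)$. If a prime $p\in(n,2n)$ divides the first factor, then $2n-k\le p$. In that case $2n-2k\le2(p-n)<p$, so $p$ does not divide the second. The denominator of $\beta_n$ thus divides
\[
\lcm(1,\dots,2n)^2\prod_{n<p<2n}p^{-1}=\exp\big((3+o(1))n\big).
\]
Since $\log433<6.071$, the numerator of $\beta_n$ is at most $\exp(9.08n)$ in absolute value.

\emph{Divisibility.} Let $p$ be a Wieferich prime with $2n<p\le12n-13$, and put
\[
G=c+\sum_{m\ge1}\sigma_{p-2}(m)q^m,\qquad c=-\frac{B_{p-1}}{2(p-1)} .
\]
Let $W$ be the Fricke involution of level $2$. If $\phi$ has weight $k$ on $\Gamma_0(2)$, then $\phi+2^{1-k/2}\phi|W|U$ has level one \cite[\S3]{Se73}. We apply this to $\phi=F(z)G(2z)$. Since $F|W=-F$ and $G(2z)|W=2^{-(p-1)/2}G$, we find that
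\[
\Phi=(FG)|U-2^{p-1}F(z)G(2z)
\]
is a modular form of weight $p+1$ and level one. Because $F|U=F$, the constant $c$ contributes $(1-2^{p-1})cF$ to $\Phi$. This is divisible by $p$, since $v_p(c)=-1$ by von Staudt's theorem and $p^2\mid2^{p-1}-1$. Also $\sigma_{p-2}(m)\equiv\sigma_{-1}(m)\pmod p$ for $m\le2n$. So $\Phi$ is $p$-integral and agrees with $L$ modulo $p$ up to $q^n$. The polynomial $A_n$ is $p$-integral by \eqref{eq:closed}, and therefore
\begin{equation}\label{eq:beta}
\beta_n\equiv\ct\big(A_n(j)\Phi\big)\pmod p .
\end{equation}

As polynomials in $E_4$ and $E_6$ over $\F_p$, the forms $E_{p-1}$ and $E_{p+1}$ are coprime, and their $q$-expansions modulo $p$ are $1$ and $E_2$ \cite[\S3]{SD73}. Their only common zero is the origin, so they generate the unit ideal of the graded ring $\F_p[E_4,E_6,\Delta^{-1}]$. In this ring we can write
\[
\Phi=u(j)E_{p+1}+vE_{p-1},
\]
with $u$ a polynomial and $v$ of weight $2$. Choose $a\in\{0,1,2\}$ and $b\in\{0,1\}$ with $p-1+4a+6b=12d$, so that $d\le n$. Then $E_{p-1}E_4^aE_6^b\Delta^{-d}$ is a monic polynomial of degree $d$ in $j$. Reducing $u$ modulo this polynomial and modifying $v$, we may assume that $\deg u<n$.

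We lift $u$ and $v$ to characteristic zero, and obtain $\Phi\equiv u(j)E_2+v\pmod p$ as $q$-series. The form $A_n(j)v$ is weakly holomorphic of weight $2$, so its constant term vanishes by the residue theorem. By \eqref{eq:orthogonality} and \eqref{eq:beta}, we conclude that $\beta_n\equiv0\pmod p$.

\emph{Conclusion.} The Wieferich primes in $(2n,12n-13]$ have product at most $\exp(9.08n)$, while all primes in this range have product $\exp((10+o(1))n)$. So at least $0.9n/\log(12n)$ odd primes up to $12n$ are non-Wieferich. Given a large $y$, we choose $n=2^t$ with $12n\le y<24n$. This yields at least $y/(27\log y)$ such primes up to $y$, and Lemma \ref{lm:Wieferich} follows.

\end{document}
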